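# The fundamental group at infinity of a CAT(0) manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** For n ≥ 6 we determine exactly which pro-groups occur as the fundamental group at infinity of a CAT(0) n-manifold, with no regularity assumption on the metric. All of them occur for CAT(0) cube complexes. The description gives a new obstruction to the existence of CAT(0) metrics. With it we disprove, in every dimension n ≥ 5, the characterization of CAT(0) manifolds conjectured by Adiprasito and Funar. We also show that a CAT(0) manifold which is locally bi-Lipschitz to ℝⁿ is homeomorphic to ℝⁿ.

## 1. Introduction

A *CAT(0) manifold* is a complete CAT(0) space which is a topological manifold without boundary. The problem of describing these manifolds goes back to Gromov [Gr].

A CAT(0) n-manifold is homeomorphic to ℝⁿ if n ≤ 4; the case n = 4 is due to Lytchak, Nagano and Stadler [LNS]. The same holds for piecewise Euclidean metrics on PL triangulations, by Stone [St], and under certain asymptotic hypotheses [Na, CS]. For n ≥ 5, Davis and Januszkiewicz [DJ] found non-Euclidean examples. Ancel and Guilbault [AG] showed that the interior of every compact contractible PL n-manifold, n ≥ 5, carries a CAT(0) metric.

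These examples are detected by the *fundamental pro-group at infinity* $\pi_1^\infty$. This is the inverse sequence of fundamental groups of complements of an exhaustion by compact sets, up to pro-isomorphism [Gu]. It is independent of the base ray when the bonding maps are onto, as they will be here. A contractible open n-manifold with n ≥ 5 is ℝⁿ exactly when $\pi_1^\infty$ is trivial [Si].

The strongest necessary conditions known so far are due to Adiprasito and Funar [AF1]. If $M^n$, n ≥ 5, has a *polyhedral* CAT(0) metric, then:

- M is *pseudo-collarable*: it is exhausted by compact submanifolds $M_j$ such that each inclusion $\partial M_j\to M\setminus\operatorname{int}M_j$ is a homotopy equivalence.
- $\pi_1^\infty(M)$ is *strongly perfectly semistable*: it is represented by finitely presented groups and epimorphisms, and the kernel of each composite is the normal closure of a finitely generated perfect subgroup.
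- The Chapman–Siebenmann obstruction $\tau_\infty(M)\in\lim^1\mathrm{Wh}(\pi_1^\infty M)$ vanishes.

They conjectured that, for contractible M, these conditions suffice for a CAT(0) cubulation [AF2, final remark]. They also asked whether slightly weaker conditions suffice for a CAT(−1) metric [AF1, Question 3]. Lytchak, Nagano and Stadler asked whether every CAT(0) manifold carries a piecewise Euclidean CAT(0) metric, and for necessary and sufficient conditions for the existence of a CAT(0) metric [LNS, Questions 1.2 and 1.3].

Following Hausmann and Vogel [HV], call a group *locally perfect* if every finite subset lies in a finitely generated perfect subgroup.

**Theorem A.** *Let n ≥ 6. For an inverse sequence of groups $\mathbf G$, the following are equivalent.*

1. *$\mathbf G$ is pro-isomorphic to $\pi_1^\infty$ of a CAT(0) n-manifold.*
2. *$\mathbf G$ is pro-isomorphic to $\pi_1^\infty$ of a CAT(0) cube complex which is an n-manifold.*
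3. *$\mathbf G$ is pro-isomorphic to $(\Gamma/\Gamma_i)_{i\ge0}$, where $H_2(\Gamma;\mathbb Z)=0$ and $\Gamma=\Gamma_0\ge\Gamma_1\ge\cdots$ are normal subgroups such that, for every i:*
   - *(a) $\Gamma_i$ is locally perfect;*
   - *(b) $\Gamma/\Gamma_i$ is finitely presented;*
   - *(c) some homomorphism from a finitely presented group to Γ is surjective on $H_2(-;\mathbb Z[\Gamma/\Gamma_i])$.*

Conditions (a) and (b) imply strong perfect semistability, now without the polyhedral hypothesis. Their new content is that the finitely generated perfect subgroups lie in a single group Γ which maps to the whole sequence. This group has a geometric meaning.

**Theorem B.** *Every CAT(0) n-manifold X, n ≥ 4, contains a closed set Z of Hausdorff dimension at most n−4 with the following properties. The group $\Gamma=\pi_1(X\setminus Z)$ is locally perfect. For each $p\in X$ there are compatible epimorphisms*
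$$\Gamma\to\pi_1(X\setminus\bar B_s(p)),\qquad s=1,2,\dots,$$
*with locally perfect kernels.*

*In particular, if the inverse limit of $\pi_1^\infty(X)$ is nontrivial, then it contains a nontrivial finitely generated perfect subgroup.*

**Theorem C.** *For every n ≥ 5 there is a contractible open subset M of ℝⁿ which is pseudo-collarable, has strongly perfectly semistable $\pi_1^\infty$ and has $\tau_\infty(M)=0$, but is not homeomorphic to any complete CAT(0) space.*

So the conjecture of [AF2] is false, and Question 3 of [AF1] has a negative answer, in every dimension n ≥ 5. The method also extends Stone's theorem beyond polyhedral metrics.

**Theorem D.** *A CAT(0) n-manifold is homeomorphic to ℝⁿ if it is locally bi-Lipschitz to ℝⁿ, or if all its iterated spaces of directions of dimension at least 2 are simply connected.*

Theorem A answers the two questions of [LNS] at the level of $\pi_1^\infty$. We do not claim a classification up to homeomorphism.

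Theorem B rests on two facts. Discs which avoid the geodesics from p to Z can be pushed to infinity (§3). The local fundamental groups of $X\setminus Z$ are locally perfect (§4). These are combined in §5. Theorem C is proved in §6, and the cube complexes are built in §7.

## 2. Preliminaries

### Groups

Finitely many finitely generated perfect subgroups of a group generate another such subgroup. Hence a group generated by locally perfect subgroups is locally perfect. So is every quotient of a locally perfect group.

Let $LP(G)$ be the normal subgroup generated by all finitely generated perfect subgroups of G. Then **$G/LP(G)$ has no nontrivial finitely generated perfect subgroup**. Indeed, lifts $x_1,\dots,x_r$ of generators of such a subgroup satisfy $x_j=c_j(x)q_j$. Here each word $c_j$ is a product of commutators, and the $q_j$ lie in a finitely generated perfect group Q. Thus $\langle x_1,\dots,x_r,Q\rangle$ is perfect and lies in $LP(G)$.

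Similarly, every finitely generated perfect group is a quotient of a group $\langle x_j\mid x_j=c_j(x)\rangle$. This is the fundamental group of a finite acyclic 2-complex, an observation due to Hausmann. A group is *superperfect* if $H_1=H_2=0$. Fundamental groups of acyclic complexes are superperfect.

### Spaces

We write $B_r$, $\bar B_r$ and $S_r$ for open balls, closed balls and spheres, and $d_p=d(p,\cdot)$. For basic comparison geometry see [BH].

Let X be a proper CAT(1) homology m-manifold, m ≥ 2. This includes all CAT(0) m-manifolds. We use the following facts [LN1, §§4–5], [LN2, §§2–3].

- X is geodesically complete, and every direction is the direction of a geodesic.
- The space of directions $\Sigma_y$ is a compact CAT(1) homology (m−1)-manifold with the homology of $S^{m-1}$. It is homotopy equivalent to small punctured balls about y.
- The logarithm from $B_r(y)$ to the tangent cone $C(\Sigma_y)$ changes distances by $o(r)$ as r → 0.
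- Homology manifolds of dimension at most 2 are manifolds.

If A is closed in an orientable, locally contractible homology m-manifold U, then [Br, §V.9]
$$H_k(U,U\setminus A)\cong H_c^{m-k}(A).\tag{1}$$
In particular, a closed set of Hausdorff dimension at most m−2 is nowhere dense and separates no connected open set.

### Strainers

We need the following properties of the (k,δ)-strained points of Lytchak and Nagano.

**(S1)** In a proper, geodesically complete CAT(0) space, the (k,δ)-strained points form an open set. Whether x is strained depends only on $\Sigma_x$. If it is, then $\Sigma_x$ contains points $v_1,\dots,v_k$ with $|d(v_i,v_l)-\pi/2|<2\delta$ for $i\ne l$, such that the set of antipodes of each $v_i$ has diameter at most 2δ. An antipode is a point at distance π. See [LN1, §§6–7] or [LNS, §4].

Now let X be a CAT(0) n-manifold, n ≥ 4. For 0 ≤ k ≤ n put $\delta_k=12^{k-n}/(100n^2)$, and let $O_k$ be the set of $(k,\delta_k)$-strained points. Thus $O_0=X$. Near each $x\in O_k$ there is a Lipschitz map F to $\mathbb R^k$, called a $(k,\delta_k)$-strainer map.

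**(S2)** $X\setminus O_k$ has Hausdorff dimension at most k−1 [LN1, Theorem 1.6].

**(S3)** The point x has arbitrarily small open neighbourhoods V such that F(V) is open and $F:V\to F(V)$ is a Hurewicz fibration with contractible fibres. Every compact fibre of F has a neighbourhood on which F is a Hurewicz fibration. The fibres of F are homology (n−k)-manifolds in which small open balls are contractible [LN2, §5.3]. If k = n, then F is locally a bi-Lipschitz chart [LN1, Corollary 11.2].

**(S4)** Suppose k < n and z lies in a fibre Π of F. For small r, the map $(F,d_z)$ is a $(k+1,\delta_{k+1})$-strainer map on a neighbourhood of $\Pi\cap B_r(z)\setminus\{z\}$. In particular, this punctured ball lies in $O_{k+1}$ [LN2, §5.2].

We set
$$R=O_{n-3},\qquad Z=X\setminus R.$$
By (S1) and (S2), Z is closed and $\dim_H Z\le n-4$.

**Lemma 2.1.** *A small punctured ball as in (S4) is connected if k ≤ n−2. Its fundamental group is finitely generated and perfect if k ≤ n−3, and trivial if k = n−3.*

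*Proof.* The ball in Π is a contractible homology (n−k)-manifold, so the punctured ball has the homology of $S^{n-k-1}$. Apply (S3) to the compact fibres of $(F,d_z)$. It follows that $d_z$ restricts to a fibration from the punctured ball to (0,r). Its fibre is a compact, locally contractible homology (n−k−1)-manifold, and so has finitely generated fundamental group. If k = n−3, this fibre is $S^2$. ∎

## 3. Pushing discs to infinity

Call an open set D *1-LC at y* if $y\in\bar D$ and every neighbourhood U of y contains a neighbourhood V with the following property: every map from $S^0$ or $S^1$ to $D\cap V$ extends to a map of the disc into $D\cap U$.

**Lemma 3.1.** *Let K be a compact subset of a proper CAT(1) space X, and let $h:K\to[0,b]$ be continuous, with b > 0. Put $D_t=X\setminus\{h\le t\}$. Suppose that $D_{h(y)}$ is 1-LC at y whenever h(y) > 0. Then the pair $(D_0,D_b)$ is 2-connected.*

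*Proof.* Let $f:(\Delta,\partial\Delta)\to(D_0,D_b)$, where Δ is a simplex of dimension at most 2. Let τ be the supremum of those t ≤ b for which f is homotopic in $D_0$, rel boundary, to a map into $D_t$. A compact subset of $D_t$ lies in $D_{t'}$ for some t′ > t. Hence τ > 0. For the same reason it suffices to homotope f into $D_\tau$, since this forces τ = b.

Put $\Lambda=\{h=\tau\}$. By compactness, for each ε > 0 there is ε′ > 0 with the following property. For every $y\in\Lambda$, maps from $S^0$ or $S^1$ to $D_\tau\cap B_{\varepsilon'}(y)$ extend over the disc in $D_\tau\cap B_\varepsilon(y)$.

Homotope f into $D_t$ with t close to τ. Then $f(\Delta)\setminus D_\tau$ is as close to Λ as we wish. Triangulate Δ finely, and keep f on all simplices which it maps into $D_\tau$. Move the other vertices to nearby points of $D_\tau$. Then fill in the other edges and triangles by small paths and discs in $D_\tau$.

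The new map is as close to f as we wish and differs from it only near Λ. So the geodesic homotopy between the two maps stays in $D_0$. ∎

In the next two lemmas, X is a proper CAT(1) homology manifold of dimension at least 2, and $p\in X$. For $t\le d_p(z)<\pi$, let $\Phi_t(z)$ be the point of $[z,p]$ at distance t from z. The first lemma is a version of an observation of P. Thurston [Th].

**Lemma 3.2.** *If $0<t<\pi/4$ and $0<d_p(w)<\pi-t$, then $\Phi_t^{-1}(w)$ is nonempty, compact and connected.*

*Proof.* Let $B=B_{\pi/4}(w)$, and choose $q\ne w$ in $B\cap[w,p]$. Put $A=\{z\in B:w\in[q,z]\}$. The fibre is $A\cap S_t(w)$, which is compact and, by geodesic completeness, nonempty.

Both B and $B\setminus A$ are star-shaped about q, so $H^1_c(A)=0$ by (1). If the fibre were disconnected, radial projection would split $A\cap\{d_w\ge t\}$ into two disjoint closed noncompact sets. Since A is connected, this would give $H_c^1(A)\ne0$. ∎

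Say that a space of directions Σ has **property (Q)** if $\Sigma\setminus\bar B_\theta(v)$ is nonempty and simply connected for all $v\in\Sigma$ and $0<\theta<\pi$.

**Lemma 3.3.** *Suppose that $0<d_p(y)<\pi$ and that $\Sigma_y$ has (Q). Let ψ be a Lipschitz function with ψ(y) = 0. Suppose that, for some c > 0,*
$$\psi(\Phi_tz)\le\psi(z)-ct\tag{2}$$
*for all z near y and all small t ≥ 0. Then $D=\{\psi>0\}$ is 1-LC at y.*

*Proof.* Let L be a Lipschitz constant for ψ. Choose $\theta\in(\pi/2,\pi)$ with $2L(\pi-\theta)<c$, and put
$$C_r=\{z:0<d(y,z)<r,\ \angle_y(p,z)>\theta\}.$$
These sets are nonempty.

*Step 1: $C_r\subset D$ for small r.* Let $z\in C_r$ and $t=d(y,z)$. In the spherical comparison triangle for p, y, z, the angle at y exceeds θ. So for small r the angle at z is less than $2(\pi-\theta)$. Hence $d(\Phi_tz,y)\le2(\pi-\theta)t$, and (2) gives ψ(z) > 0.

*Step 2: $C_r$ is simply connected for small r.* We argue as in [Kr]. The directions of the points of $C_r$ form an open set $O\subset\Sigma_y$, which is simply connected by (Q).

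Let $f:\partial\Delta\to C_r$, where Δ is a simplex of dimension 1 or 2. After a radial homotopy, f maps into some $S_\rho(y)$. For t ≤ ρ, let $f_t$ be its radial projection to $S_t(y)$. The directions of f extend to a map $g:\Delta\to O$.

Fix μ > 0. Triangulate Δ so that g-images of simplices have diameter less than μ, and f-images of boundary simplices have diameter less than μρ. Then $f_t$-images of boundary simplices have diameter at most 2μt. For each interior vertex u, choose a geodesic from y with direction g(u), and send u to its point at distance t from y. For small t, adjacent vertices then have images less than 2μt apart.

Extend $f_t$ over the remaining simplices by geodesic coning. Small balls are convex, so each simplex maps into the ball of radius 10μt about the image of one of its vertices. These balls lie in $C_r$ if μ is small compared with the distance from g(Δ) to $\Sigma_y\setminus O$. Thus $f_t$, and hence f, extends over Δ in $C_r$.

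*Step 3: there is η ∈ (0,1) such that $\Phi_t^{-1}(B_{\eta t}(y))\subset C_{2t}$ for all small t.* Suppose $w=\Phi_tz\in B_{\eta t}(y)$, and put $q=\Phi_ty$. For small t, comparison gives $d(\Phi_tw,q)\le2\eta t$. Therefore
$$d(z,q)\ge(2-2\eta)t,\qquad d(y,q)=t,\qquad |d(y,z)-t|<\eta t.$$
The logarithm changes these distances by o(t). So $\angle_y(q,z)>\theta$ if η and t are small.

*Step 4.* Given a neighbourhood U of y, choose t small with $B_{2t}(y)\subset U$, and put $V=B_{\eta t}(y)$. Each $w\in D\cap V$ has a $\Phi_t$-preimage $z\in C_{2t}$, and $[w,z]\subset D\cap U$ by (2). So any two points of $D\cap V$ are joined in $D\cap U$.

Let γ be a loop in $D\cap V$. Divide it into arcs lying in convex open balls $W_j\subset D\cap V$. Since $\Phi_t$ is proper over V, Lemma 3.2 shows that each open set $\Phi_t^{-1}(W_j)$ is connected, and hence path connected. Lift the division points and join consecutive lifts in these sets. This gives a loop γ′ in $C_{2t}$ such that $\Phi_t\gamma'$ is homotopic to γ in $D\cap V$.

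The loops $\Phi_u\gamma'$, for 0 ≤ u ≤ t, lie in $D\cap U$. By Steps 1 and 2, γ′ contracts in $D\cap U$. So γ does too. ∎

Call a space of directions Σ *mild* if, among Σ and its iterated spaces of directions, all those of dimension at least 2 are simply connected. Call a point x mild if $\Sigma_x$ is mild.

**Lemma 3.4.** *A mild Σ of dimension m ≥ 1 has (Q).*

*Proof.* If m = 1, then Σ is a circle and $\bar B_\theta(v)$ is an arc. Let m ≥ 2. By induction, every space of directions of Σ has (Q).

Apply Lemma 3.1 with $K=\bar B_\theta(v)$ and $h=d_v$. Its hypothesis follows from Lemma 3.3, with p = v and $\psi=d_v-d_v(y)$. So it suffices to show that $\Sigma\setminus\{v\}$ is simply connected.

For m = 2 this holds because $\Sigma=S^2$. For m ≥ 3 it follows from van Kampen's theorem, since Σ and a small punctured ball about v are both simply connected. ∎

From here until the end of §5, X is a CAT(0) n-manifold with n ≥ 4.

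**Lemma 3.5.** *Every point x of R is mild.*

*Proof.* Put $\delta=\delta_{n-3}$. Let Σ be obtained from $\Sigma_x$ by taking spaces of directions j times. If dim Σ = 2, then $\Sigma=S^2$. So assume dim Σ ≥ 3, that is, j ≤ n−4.

The vertex of the cone $\mathbb R^j\times C(\Sigma)$ is (n−3,δ)-strained. This follows by induction on j. If the vertex of such a cone is strained, then all its points are, by openness and scaling. Moreover, the tangent cone at (0,v) is $\mathbb R^{j+1}\times C(\Sigma_v\Sigma)$.

Write the unit vectors given by (S1) as $v_i=(a_i,\lambda_iw_i)$, with $a_i\in\mathbb R^j$, $w_i\in\Sigma$ and 1 ≤ i ≤ n−3. Then
$$\cos d(v_i,v_l)=\langle a_i,a_l\rangle+\lambda_i\lambda_l\cos d(w_i,w_l).$$
Suppose all $\lambda_i^2\le1/(2n)$. Then the Gram matrix of the $a_i$ is entrywise within 1/n of the identity, so it is invertible. This is impossible because j < n−3. Hence $\lambda_i>\delta$ for some i.

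Let w′ be an antipode of $w_i$. Suppose w″ were an antipode of both $w_i$ and w′. Then $(-a_i,\lambda_iw')$ and $(-a_i,\lambda_iw'')$ would be antipodes of $v_i$ at angular distance at least $2\lambda_i>2\delta$, contrary to (S1).

Thus the contractible open sets $B_\pi(w_i)$ and $B_\pi(w')$ cover Σ. Their intersection is connected because $H_1(\Sigma)=0$. So Σ is simply connected. ∎

Fix $p\in X$ and put $U_s=X\setminus\bar B_s(p)$.

**Proposition 3.6.** *Let $Y\subset\bar B_s(p)$ be a compact set which contains p and is star-shaped about p. If every point of $\bar B_s(p)\setminus Y$ is mild, then the pair $(X\setminus Y,U_s)$ is 2-connected.*

*Proof.* Rescale so that s < π. Apply Lemma 3.1 with $K=\bar B_s(p)$, $h=d_Y$ and b = s. Then $D_0=X\setminus Y$ and $D_b=U_s$.

Let $y\in K$ with $\tau=d_Y(y)>0$. Then $D_\tau=\{\psi>0\}$, where
$$\psi=\max(d_Y-\tau,\ d_p-s).$$
The geodesic homothety towards p with ratio λ ≤ 1 is λ-Lipschitz and maps Y into itself. Therefore
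$$d_Y(\Phi_tz)\le d_Y(z)-t\,d_Y(z)/d_p(z).$$
So ψ satisfies (2) near y. By Lemmas 3.3 and 3.4, $D_\tau$ is 1-LC at y. ∎

## 4. Extending coverings

All bundles in this section are principal bundles with a discrete group H.

Let Y be closed in an open set $U\subset X$, with $\dim_HY\le n-3$, and let E be a bundle over $U\setminus Y$. Say that E is *trivial near x* if it is trivial on $V\setminus Y$ for some neighbourhood V of x.

Since Y is nowhere dense and nowhere separating, locally constant functions extend uniquely across it. Applying this to transition functions shows that E extends over the open set of points near which it is trivial. For the same reason, $\pi_1(U\setminus Y)\to\pi_1(U)$ is onto when U is connected.

**Lemma 4.1.** *If Y is closed in an open ball $B\subset\mathbb R^n$ and $\dim_HY\le n-3$, then $B\setminus Y$ is simply connected.*

*Proof.* Take a polygonal loop in $B\setminus Y$. The points from which the cone on this loop meets Y lie in a locally Lipschitz image of $Y\times S^1\times[1,\infty)$. That set has dimension at most n−1. Cone from any other point of B. ∎

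**Proposition 4.2.** *The bundle E extends over U in each of the following cases:*

- *(i) $Y\subset R$;*
- *(ii) H has no nontrivial finitely generated perfect subgroup.*

*Proof.* Extend E over all points near which it is trivial, and shrink Y accordingly. Then E is trivial near no point of Y. Suppose that Y is nonempty. Let k ≤ n be maximal with $Y\cap O_k\neq\emptyset$, and choose x in this intersection. In case (i) we have k ≥ n−3. We show that E is trivial near x, a contradiction.

If k = n, this follows from the bi-Lipschitz chart and Lemma 4.1.

Let k < n. Take a fibration $F:V\to W$ as in (S3), with $x\in V\subset U$ and W a ball about F(x). By (S4) and the maximality of k, Y meets each fibre in a closed discrete set. Choose a section $\sigma:W\to V$ with $\sigma(F(x))\notin Y$. Shrink W, and replace V by its preimage, so that σ misses Y.

A Hurewicz fibration over a metric space has a continuous lifting function which lifts constant paths to constant paths. So for a loop α in V, small homotopies of Fα lift to small homotopies of α.

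*Suppose k = n−1.* Then $\dim_HF(Y\cap V)\le k-2$. Let α be a loop in $V\setminus Y$. A polygonal approximation followed by a generic small translation moves Fα off $F(Y\cap V)$. Lifting this homotopy, we may assume that α meets only fibres disjoint from Y. The fibres are contractible, so α is homotopic within them to σFα. This loop contracts in σ(W). Hence E is trivial on $V\setminus Y$.

*Suppose k ≤ n−2.* By Lemma 2.1, $\Pi\setminus Y$ is path connected for every fibre Π. We claim that E is trivial on $\Pi\setminus Y$.

- If k = n−2, then $F(Y\cap V)$ has empty interior. A loop in $\Pi\setminus Y$ can therefore be moved, within $V\setminus Y$, into a nearby fibre disjoint from Y. There it contracts.
- If k ≤ n−3, then Lemma 2.1 shows that the holonomy is trivial on a small punctured ball in Π about each point of $\Pi\cap Y$. In case (i) this is because k = n−3. In case (ii) it follows from the assumption on H. So the restriction of E extends over the contractible space Π, and is trivial.

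Choose a section of E over σ(W). Extend it to a function $e:V\setminus Y\to E$ by parallel transport within the sets $\Pi\setminus Y$. It remains to check that e is continuous along every path $\alpha:[0,1]\to V\setminus Y$.

Fix $t_0$, and choose a path β from $\sigma F\alpha(t_0)$ to $\alpha(t_0)$ which lies in their common fibre and misses Y. Relative homotopy lifting gives a map $A:[0,1]^2\to V$ with
$$FA(u,t)=F\alpha(t),\quad A(0,t)=\sigma F\alpha(t),\quad A(1,t)=\alpha(t),\quad A(u,t_0)=\beta(u).$$
For t near $t_0$, the paths $A(\cdot,t)$ miss Y, and transport along them gives $e(\alpha(t))$. So $e\circ\alpha$ is continuous at $t_0$. Hence E has trivial holonomy on $V\setminus Y$. ∎

**Corollary 4.3.**

1. *If $Y\subset X$ is closed and $\dim_HY\le n-3$, then $\pi_1(R\setminus Y)\to\pi_1(R)$ is an isomorphism.*
2. *If $U\subset X$ is open and connected, then $\pi_1(U\cap R)\to\pi_1(U)$ is onto with locally perfect kernel.*

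*Proof.* (1) The map is onto. It is injective because the universal covering of $R\setminus Y$ extends over R.

(2) Let B be an open ball and $G=\pi_1(B\cap R)$. The bundle with holonomy $G\to G/LP(G)$ extends over the contractible set B. So $G=LP(G)$.

Let N be the normal subgroup of $\pi_1(U\cap R)$ generated by the images of these groups, over all balls $B\subset U$. It is locally perfect and lies in the kernel. The bundle with group $\pi_1(U\cap R)/N$ is trivial near every point of U, so it extends over U. Hence N is the whole kernel. ∎

## 5. The necessary conditions

**Proof of Theorem B.** Let $Y_s$ be the union of $\{p\}$ and all geodesics from p to $Z\cap\bar B_s(p)$. It is compact and star-shaped. Apart from p, it is a Lipschitz image of $(Z\cap\bar B_s(p))\times[0,1]$, so $\dim_HY_s\le n-3$.

Choose a base point $x_0\in R$ outside all the $Y_s$, $s\in\mathbb N$. An extension of $[p,x_0]$ beyond $x_0$ misses every $Y_s$ and serves as base ray. Inclusions induce
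$$\Gamma=\pi_1(R)\xleftarrow{\ \cong\ }\pi_1(R\setminus Y_s)\longrightarrow\pi_1(X\setminus Y_s)\xleftarrow{\ \cong\ }\pi_1(U_s).$$
The first isomorphism is Corollary 4.3(1). The last follows from Lemma 3.5 and Proposition 3.6. The middle map is onto with locally perfect kernel, by Corollary 4.3(2).

These maps are compatible because $Y_s$ increases with s. Corollary 4.3(2) with U = X shows that Γ is locally perfect. Finally, if the inverse limit is nontrivial, then so is some $\pi_1(U_s)$. The image of Γ in the limit is then a nontrivial locally perfect group. ∎

**Proof of Theorem D.** By the results recalled in §1, we may assume n ≥ 5, and it suffices to show that each $U_s$ is simply connected.

If X is locally bi-Lipschitz to ℝⁿ, then Lemma 4.1 shows that the universal covering of R extends over X. So Γ = 1, and Theorem B applies. If every point is mild, apply Proposition 3.6 with $Y=\{p\}$. ∎

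**Proof of Theorem A, (1) ⇒ (3).** Write $G_s=\pi_1(U_s)=\Gamma/N_s$. Since $\dim Z\le n-4$, the duality (1), applied to covering spaces, gives
$$H_k(U,U\cap R;\mathbb ZG)=0\qquad(k\le3)\tag{3}$$
for every connected open $U\subset X$ and every quotient G of $\pi_1(U)$. In particular $H_2(R)=0$, so $H_2(\Gamma)=0$.

The inclusion $U_{s+1}\to U_s$ is homotopic to the radial projection onto the compact set $S_{s+1}(p)$. Also, $U_s$ has the homotopy type of a simplicial complex. So, up to homotopy, the inclusion factors through a finite connected complex:
$$U_{s+1}\to L_s\to U_s.$$
Since $G_{s+1}\to G_s$ is onto, every $G_s$ is finitely generated.

For each of finitely many generators h of $\pi_1(L_s)$, choose $g\in G_{s+1}$ with the same image in $G_s$. Add the relation that h equals the image of g. This gives a finitely presented group H and epimorphisms $G_{s+1}\to H\to G_s$.

The kernel of $G_{s+1}\to H$ is normally generated by finitely many elements of $N_s/N_{s+1}$. Choose a finitely generated perfect group $P\le N_s$ containing lifts of them. Put
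$$\Gamma_s=N_{s+1}\langle\!\langle P\rangle\!\rangle\quad(s\ge1),\qquad\Gamma_0=\Gamma.$$
Then $N_{s+1}\le\Gamma_s\le N_s$, so $(\Gamma/\Gamma_s)$ represents $\pi_1^\infty(X)$. The group $\Gamma_s$ is locally perfect. The group $\Gamma/\Gamma_s$ is the quotient of H by the normal closure of the image of P, so it is finitely presented. This proves (a) and (b).

Condition (c) is trivial for s = 0. For s ≥ 1, put $G=\Gamma/\Gamma_s$ and t = s+1, and use coefficients ℤG throughout. For u = t and u = t+1, Proposition 3.6 and (3) give compatible maps
$$H_2(U_u)\twoheadrightarrow H_2(X\setminus Y_u)\cong H_2(R\setminus Y_u)\twoheadrightarrow H_2(\Gamma).$$
Hence $H_2(L_t)$ maps onto $H_2(\Gamma)$.

The chain complex of the 2-skeleton of $L_t$ is finitely generated and free over ℤG. By (3), its map to the singular chain complex of $X\setminus Y_t$ is chain homotopic to a map into that of $R\setminus Y_t$. The latter map involves only finitely many singular simplices of $R\setminus Y_t$.

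So there is a finite connected complex $L'\to R\setminus Y_t$ such that $H_2(L')\to H_2(\Gamma)$ is onto. This map factors through $H_2(\pi_1L')$, which proves (c). ∎

## 6. Proof of Theorem C

### The groups

We construct finite presentations with acyclic presentation complexes $K_j$ and groups $G_j$, starting from the empty presentation. The construction is in the spirit of Rips [Ri].

Given the presentation of $G_{j-1}$, put $\ell=j+7$ and choose a large $N>2^{2\ell+3}$. Add generators $y_a$ for $a\in\mathbb Z/N$, and add the relators
$$s_a=y_{a+2}\prod_{i=1}^{\ell}\,[y_{a+2^{2i}},\,y_{a+2^{2i+1}}].$$
Modify the old relators by inserting a block $y_by_{b+1}\cdots y_{b+\ell}$ after every letter. Take N large enough that distinct blocks can be chosen to share no generator.

The exponent-sum matrix is block triangular. Its diagonal blocks are the old matrix and a permutation matrix. So $K_j$ is acyclic.

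The $y_a$ and $s_a$ form an acyclic subcomplex. Collapsing it gives a map $q_j:K_j\to K_{j-1}$ which is onto on $\pi_1$. It is an isomorphism on homology with coefficients $\mathbb ZG_{j-1}$, because these coefficients are constant on the collapsed subcomplex.

For i < j, the kernel of $G_j\to G_i$ is normally generated by the generators added after stage i. The relators added after stage i involve only these generators, and have a unimodular exponent-sum matrix. So these generators generate a perfect subgroup. Thus $(G_j)$ is strongly perfectly semistable.

**Lemma 6.1.** *For j ≥ 1, $K_j$ has a locally CAT(−1) piecewise hyperbolic metric, and the least area of a 2-cell tends to infinity with j. Moreover $G_j\ne1$.*

*Proof.* All relators are cyclically reduced and have length at least ℓ. We check that no cyclic two-letter subword occurs twice, even up to inversion.

The differences $2^u-2^v$, for distinct $u,v\in\{1,\dots,2\ell+1\}$, are pairwise distinct modulo N and differ from ±1. So the indices of two adjacent letters of $s_a$ determine a and the two offsets. Within $s_a$, a pair of indices repeats only inside a commutator $bcb^{-1}c^{-1}$. The three two-letter subwords of this commutator are distinct up to inversion.

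In a modified old relator, adjacent new letters have indices differing by 1. Every two-letter subword of such a relator contains a letter of a block, and the blocks are disjoint. So these subwords do not repeat either.

Hence the link of the vertex of $K_j$ is a simple graph. Let a be the side length of the regular hyperbolic heptagon with angles 2π/3. Realize each relator of length k by the regular hyperbolic k-gon of side a. Its angle $\alpha_k$ satisfies
$$\sin(\alpha_k/2)=\cos(\pi/k)/\cosh(a/2).$$
So $2\pi/3\le\alpha_k\le\alpha_\infty<\pi$. The link condition [BH, II.5] holds, and the area $k(\pi-\alpha_k)-2\pi$ tends to infinity with k.

No relator contains $y_a^{\pm2}$. So the two ends of the edge $y_a$ are more than π apart in the link. This edge is therefore a closed local geodesic, and is nontrivial in $G_j$. ∎

**Lemma 6.2.** *The group $\varprojlim G_j$ is nontrivial and has no nontrivial finitely generated perfect subgroup.*

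*Proof.* It maps onto $G_1\ne1$. Let T be a finite simplicial 2-complex with perfect fundamental group and with t triangles. By §2, it suffices to show that every homomorphism $\pi_1T\to G_j$ is trivial when j is large.

Represent the homomorphism by a map $T\to K_j$ which sends edges to local geodesics. The boundary of each triangle lifts to a geodesic triangle in the CAT(−1) universal cover. By Reshetnyak's majorization theorem [AKP], it can be filled by a 1-Lipschitz image of a hyperbolic triangle. With these fillings, the image of T has area at most πt.

For large j, the image therefore misses an interior point of every 2-cell. So the homomorphism factors through a free group. Perfect subgroups of free groups are trivial. ∎

### The manifold

We iterate Newman's construction of contractible manifolds [Ne]. Let n ≥ 5. Embed $K_1$ in $S^n$, with regular neighbourhood $Q_1$. Inductively, approximate $q_{j+1}:K_{j+1}\to K_j\subset\operatorname{int}Q_j$ by a PL embedding. Let $Q_{j+1}\subset\operatorname{int}Q_j$ be a regular neighbourhood of its image. Put
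$$M=S^n\setminus\bigcap_jQ_j,\qquad M_j=S^n\setminus\operatorname{int}Q_j,\qquad W_j=Q_j\setminus\operatorname{int}Q_{j+1}.$$
Each $M_j$ is simply connected by general position and acyclic by Alexander duality. So M is a contractible proper open subset of $S^n$.

Since the spines have codimension at least 3, inclusions give $\pi_1(\partial Q_j)\cong\pi_1(W_j)\cong\pi_1(Q_j)=G_j$. By excision,
$$H_*(W_j,\partial Q_{j+1};\mathbb ZG_j)=H_*(Q_j,Q_{j+1};\mathbb ZG_j)=0.$$
Poincaré–Lefschetz duality gives $H_*(W_j,\partial Q_j;\mathbb ZG_j)=0$. So $W_j$ deformation retracts onto $\partial Q_j=\partial M_j$.

Thus M is pseudo-collarable, and $\pi_1^\infty(M)=(G_j)$ with bonding maps induced by the $q_j$. The Whitehead group of a finite nonpositively curved polyhedron vanishes [Hu], so $\tau_\infty(M)=0$. By Lemma 6.2 and Theorem B, M has no complete CAT(0) metric. ∎

## 7. Realization by cube complexes

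It remains to prove (3) ⇒ (2) in Theorem A, since (2) ⇒ (1) is trivial. We work in the PL category and put m = n−1 ≥ 5. We use four known results.

- **Kervaire [Ke].** Every finitely presented superperfect group is the fundamental group of a PL homology m-sphere.
- **Cannon and Edwards** (see [Da, §10.4]). A polyhedral homology n-manifold with simply connected vertex links is a topological manifold.
- **Adiprasito–Benedetti [AB].** If a finite complex C collapses to a subcomplex C′, then the barycentric subdivision of any subdivision of C collapses to the induced subdivision of C′.
- **Adiprasito–Funar [AF1, Theorem 2].** A finite-dimensional, locally finite complex obtained from a point by a sequence of elementary expansions is PL homeomorphic to a CAT(0) cube complex.

### Plugs

Coning off acyclic submanifolds is a device from [DJ] and [AG]. Neighbourhoods of acyclic 2-complexes are used in a related way in [DT].

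A *plug* is a compact acyclic m-manifold A built from handles of index at most 2. Its boundary is a homology sphere, and $\pi_1\partial A\cong\pi_1A$. So removing the interiors of disjoint plugs from an m-manifold does not change its fundamental group.

Every finitely generated perfect subgroup of the fundamental group of an m-manifold is *carried* by a plug, that is, it is the image of the fundamental group of that plug. To see this, embed an acyclic 2-complex by general position and take a regular neighbourhood. Any finite number of such plugs can be chosen disjoint.

**Lemma 7.1.** *Let A be a plug and Π a finitely presented superperfect group. Every homomorphism $\pi_1A\to\Pi$ is induced by an embedding of A in a homology m-sphere with fundamental group Π.*

*Proof.* Take Kervaire's homology sphere, and embed the 0- and 1-handles of A according to the homomorphism. The attaching circles of the 2-handles bound disjoint embedded discs in the complement.

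The framing obstructions to embedding the 2-handles form a cochain in $C^2(A;\mathbb Z/2)$. Twisting the embedding of a 1-handle changes this cochain by the coboundary of that handle. Since $H^2(A;\mathbb Z/2)=0$, all the obstructions can be removed. ∎

### Grafting

A *marked sphere* $(N,\mathcal A)$ is a homology m-sphere with a nonempty finite family of disjoint plugs. Let $N/\mathcal A$ be the polyhedron obtained by replacing each plug with the cone on its boundary. It is a homology manifold with the homology of $S^m$.

Put $\Delta=\pi_1N$, and let K be the normal closure of the images of the plug groups. Then $\pi_1(N/\mathcal A)=\Delta/K$. We call (Δ,K) the *pair* of the marked sphere.

A *graft* is the following operation.

1. Join a base point to each plug by an arc, so that the arcs form a tree meeting the plugs only at its ends. Let A be a regular neighbourhood of the union of the plugs and the tree. Then A is a plug.
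2. Embed A in a homology m-sphere N′. Choose a nonempty finite family $\mathcal A'$ of disjoint plugs in $N'\setminus A$, such that A and $\mathcal A'$ together normally generate $\pi_1N'$.
3. Form the marked sphere $(N'',\mathcal A')$, where $N''=(N\setminus\operatorname{int}A)\cup(N'\setminus\operatorname{int}A)$.

The group $\pi_1N''$ is the pushout of $\Delta\leftarrow\pi_1A\to\pi_1N'$. The natural map on Δ and the trivial map on $\pi_1N'$ define a *bonding map*
$$\pi_1(N''/\mathcal A')\to\pi_1(N/\mathcal A).$$

**Lemma 7.2.** *Take an infinite sequence of grafts $(N_j,\mathcal A_j)$, starting from $S^m$ marked by a ball. The groups $\pi_1(N_j/\mathcal A_j)$, with these bonding maps, represent $\pi_1^\infty$ of a CAT(0) cube complex which is an n-manifold.*

*Proof.* We build compact polyhedra $X_j$ with collared boundary $S_j=N_j/\mathcal A_j$, starting with an n-ball. For the graft applied to $(N_j,\mathcal A_j)$, put
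$$L=N'/(\mathcal A_j\cup\mathcal A'),\qquad B=A/\mathcal A_j.$$
Then L is simply connected. The polyhedron B lies in both $S_j$ and L. It collapses to a union of cones joined by a tree, so it is collapsible.

Glue the cone on L to $X_j$ along B. The new boundary is $S_{j+1}$. Attach a collar $S_{j+1}\times[0,1]$ to obtain $X_{j+1}$. Let $X=\bigcup X_j$.

The link of any point of X is a PL sphere, the suspension of the boundary of a plug, or one of the polyhedra L. All of these are simply connected homology manifolds with the homology of $S^m$. So X is a topological n-manifold.

Let $C_j$ be the union of $S_j$, the cone on L and the new collar. It collapses to $S_j$. To see this, first collapse the collar, and then collapse the cone on L to the cone on B. The latter collapses to B because B is collapsible.

Triangulate each $C_j$ so that this collapse is simplicial. The $C_j$ form a locally finite family, so X has a triangulation which subdivides all of them. By [AB], its barycentric subdivision is obtained from a point by elementary expansions. By [AF1], X is homeomorphic to a CAT(0) cube complex.

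Finally, the sets $\bigcup_{l\ge j}C_l$ are cofinal neighbourhoods of infinity, and they deformation retract onto $S_j$. The map $\pi_1S_{j+1}\to\pi_1C_j\cong\pi_1S_j$ is natural on $\pi_1N_j$ and kills the loops in L. So it is the bonding map. ∎

We need two operations on marked spheres with one plug.

**Lemma 7.3.** *Suppose a marked sphere has one plug and pair (Δ,K). Each of the following pairs is the pair of a marked sphere with one plug obtained from it by grafting.*

1. *The pair $(\Delta*P,\langle\!\langle K,P\rangle\!\rangle)$, where P is the fundamental group of any finite acyclic 2-complex.*
2. *Given a finite set $F\subset K$, there are a finitely presented superperfect group Θ and a homomorphism $\theta:\Theta\to K$ whose image contains F and normally generates K in Δ, with the following property. Let J be the normal closure of any finite subset of Θ, and let P be any finitely generated perfect subgroup of $\Pi=\Theta/[\Theta,J]$. Then we can obtain the pair*
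$$\big(\Delta/\langle\!\langle\theta[\Theta,J]\rangle\!\rangle,\ \langle\!\langle\text{image of }P\rangle\!\rangle\big).$$

*Proof.* Let A be the plug.

(1) Using Lemma 7.1, graft with $\pi_1N'=\pi_1A*P$ and with one new plug carrying all of $\pi_1N'$.

(2) The set F lies in the subgroup generated by k conjugates of the image of $\pi_1A$, for some k ≥ 1. Graft with $\pi_1N'=\pi_1A$ and with k new plugs, each carrying the whole group. This does not change the pair.

For the next graft, choose the k arcs so that the plugs carry the required conjugates. Let Θ be the fundamental group of the resulting large plug, and let θ be induced by inclusion.

The group Π is finitely presented, since it is obtained by making the normal generators of J central. As Θ is perfect, the three subgroups lemma gives $[\Theta,J]=[\Theta,[\Theta,J]]$. Since $H_2(\Theta)=0$, the five-term exact sequence gives $H_2(\Pi)=0$. So we can graft with $\pi_1N'=\Pi$ and one new plug carrying P. ∎

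### Proof of Theorem A, (3) ⇒ (2)

Put $G_i=\Gamma/\Gamma_i$. A *model of level i* is a marked sphere with one plug and pair (Δ,K), together with a homomorphism $\varphi:\Delta\to\Gamma$, such that:

- **(I)** φ induces an isomorphism $\Delta/K\to G_i$;
- **(II)** φ is onto on $H_2(-;\mathbb ZG_i)$. By Shapiro's lemma, this means that $H_2(K)\to H_2(\Gamma_i)$ is onto.

Since $H_2(\Gamma)=0$, the sphere $S^m$ marked by a ball is a model of level 0. We pass from level i to level i+1 by finitely many grafts.

Given a homomorphism $P\to\Gamma_i$, with P as in Lemma 7.3(1), we may replace Δ by Δ∗P and extend φ. This preserves (I) and (II). We call it *adding a factor*. By (a), any finite subset of $\Gamma_l$ lies in the image of some such $P\to\Gamma_l$.

*Step 1.* Let $\Delta_0\to\Gamma$ be the homomorphism given by (c) at level i+1. We have $\Gamma=\varphi(\Delta)\Gamma_i$. So, after adding a factor, $\Delta\to G_{i+1}$ is onto and φ(Δ) contains the image of $\Delta_0$. Lift the images of the generators of $\Delta_0$ to Δ. The relators of $\Delta_0$ then give a finite set $\mathcal W\subset\ker\varphi$.

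*Step 2.* By (b), the kernel of $\Delta\to G_{i+1}$ is normally generated by finitely many elements $w_j$. Add a factor $P\to\Gamma_{i+1}$ containing elements $u_j$ with $\varphi(u_j)=\varphi(w_j)$. Add the elements $w_ju_j^{-1}$ to $\mathcal W$.

*Step 3: killing $\mathcal W$.* Let $\Delta_\infty$ be the free product of Δ with enough factors mapping into $\Gamma_{i+1}$ that $\Delta_\infty\to\Gamma$ is onto. Let $J_\infty$ be the kernel, and let $K_\infty$ be the preimage of $\Gamma_i$.

The group $K_\infty$ is the normal closure of the plug group and the new factors, so it is perfect. In the exact sequence
$$H_2(K_\infty)\to H_2(\Gamma_i)\to J_\infty/[K_\infty,J_\infty]\to H_1(K_\infty)=0,$$
the first map is onto by (II). Hence $J_\infty=[K_\infty,J_\infty]$.

So, after adding finitely many factors mapping into $\Gamma_{i+1}$, every element of $\mathcal W$ is a product of commutators [k,w] with $k\in K$ and $w\in\ker\varphi$. Apply Lemma 7.3(2) with F the set of all these k and w. Let J be the normal closure of lifts of the elements w, and let P = Π.

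This kills $\mathcal W$ and replaces K by its image. The map φ descends because $\theta(J)\subset\ker\varphi$. Now $\Delta_0\to\Gamma$ factors through φ, so φ is onto on $H_2(-;\mathbb ZG_{i+1})$.

Also $w_j=u_j$ now holds. So the kernel of $\Delta\to G_{i+1}$ is normally generated by the images of the factors added in Steps 2 and 3. These images generate a finitely generated perfect subgroup $P'\le K$.

*Step 4: changing the plug.* Let $x_1,\dots,x_r$ generate P′, with $x_j=c_j(x)$ for products of commutators $c_j$. Apply Lemma 7.3(2) with $F=\{x_1,\dots,x_r\}$, and choose lifts $\tilde x_j\in\Theta$. Let J be the normal closure of the elements $\tilde x_j^{-1}c_j(\tilde x)$. Then $J\subset\ker\theta$, so Δ does not change.

In Π, the element $x_j'=c_j(\tilde x)$ differs from $\tilde x_j$ by a central element. Hence $x'_j=c_j(x')$. So $P=\langle x_1',\dots,x_r'\rangle$ is perfect, and it maps onto P′. With this choice of P we obtain a model of level i+1.

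In every graft used between levels i and i+1, the group $\pi_1N'$ is mapped into $\Gamma_i$. So the bonding maps are the identity of $G_i$, except for the last one, which is the projection $G_{i+1}\to G_i$. Lemma 7.2 completes the proof. ∎
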